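\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{exam}[thm]{Example}

\newcommand{\R}{{\mathbb{R}}}
\newcommand{\Z}{{\mathbb{Z}}}
\newcommand{\C}{{\mathbb{C}}}
\newcommand{\T}{{\mathbb{T}}}
\newcommand{\SP}{{\mathbb{S}}}
\newcommand{\cA}{{\mathcal{A}}}
\newcommand{\cB}{{\mathcal{B}}}
\newcommand{\cK}{{\mathcal{K}}}
\newcommand{\fg}{{\mathfrak{g}}}
\newcommand{\ft}{{\mathfrak{t}}}
\newcommand{\fm}{{\mathfrak{m}}}
\newcommand{\bh}{{\mathbf{h}}}
\newcommand{\hm}{{\widehat{m}}}
\newcommand{\ps}{{p_{spec}}}
\newcommand{\dist}{\operatorname{dist}}

\begin{document}

\title{Flexibility away from special fibers\\ of Hamiltonian actions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\noindent
Entov and Polterovich proved that the special fiber of a Hamiltonian
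torus action on a closed monotone symplectic manifold is superheavy.
We prove a converse: every compact set avoiding this fiber becomes
displaceable after multiplication by the zero section of $T^*\T^N$,
for some $N$. We extend both statements to all compact connected Lie
groups, with the special point replaced by the convex hull of one
coadjoint orbit. For tori we also give a displacement theorem without
monotonicity. The isotopies are built from Hamiltonian delay
equations. We do not decide whether $N=1$ always suffices.
\end{abstract}

\tableofcontents

\section{Introduction and main results}

\subsection{Special fibers and stable displaceability}

Throughout, $(M^{2n},\omega)$ is a closed connected symplectic
manifold. We call it {\it monotone} if $[\omega]=\kappa c_1$ on
$\pi_2(M)$ with $\kappa>0$. We follow the conventions of \cite{EP}; in
particular $\omega(\cdot,X_H)=dH$, and $c(a,H)$ is the spectral
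invariant of a quantum homology class $a$. A closed set $S$ is {\it
superheavy} with respect to a non-zero idempotent $a$ if
$\lim_{l\to\infty}c(a,lF)/l\leq\max_S F$ for all $F\in C^\infty(M)$.

Let a torus $T$ act on $M$ with moment map $\Phi:M\to\ft^*$. Weights
are normalized so that $\exp\xi$ acts on the space of weight $w$ as
$e^{2\pi i\langle w,\xi\rangle}$. For a fixed point $x$, write $w(x)$
for the sum of the weights of $T_xM$. If $M$ is monotone, the {\it
special point}
\begin{equation}\label{eq-spec}
\ps=\Phi(x)+\kappa\,w(x)
\end{equation}
is independent of $x$. Entov and Polterovich proved that the {\it
special fiber} $\Phi^{-1}(\ps)$ is superheavy with respect to every
non-zero idempotent \cite[Theorem 1.9]{EP}. The present paper concerns
the rest of the manifold.

\medskip\noindent{\sc $\infty$-stable displaceability:}
A compact set $X\subset M$ is {\it $N$-stably displaceable} if a
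compactly supported Hamiltonian isotopy of $M\times T^*\T^N$ displaces
$X\times\T^N$ from itself. Here $\T^N$ is the zero section. For $N=1$
this is the stable displaceability of \cite{EP}. We say that $X$ is
{\it $\infty$-stably displaceable} if it is $N$-stably displaceable
for some $N$.

A heavy, and in particular a superheavy, subset of a monotone manifold
is never $\infty$-stably displaceable. Indeed, its product with $N$
meridians is heavy in $M\times\T^{2N}$ whatever the areas of the tori
\cite[Theorem 1.5, Corollary 6.4]{EP}, and so is non-displaceable
there \cite[Theorem 1.2]{EP}.

\begin{thm}\label{thm-torus}
Let a torus act in a Hamiltonian way on a monotone manifold $M$. Then
every compact set disjoint from the special fiber is $\infty$-stably
displaceable. Hence for a closed set $Y\subset\ft^*$, the preimage
$\Phi^{-1}(Y)$ is $\infty$-stably displaceable if and only if
$\ps\notin Y$.
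\end{thm}

Let us compare this with earlier work. In \cite[Theorem 1.7]{EP} the
non-special fibers are shown to be stably displaceable when the action
is {\it compressible}, meaning that $\pi_1(T)$ has finite image in
$\pi_1({\it Ham}(M))$. The general case is left open in \cite[Remark
1.11]{EP}. For toric manifolds, McDuff \cite{Mc} displaced all
non-special fibers by probes when the polytope satisfies the star
Ewald condition. This condition holds for $n\leq3$ and can fail for
$n=6$. On the Floer-theoretic side, a compact set missing a superheavy
set has vanishing relative symplectic cohomology \cite{MSV}, and this
property characterizes superheaviness \cite{AD}; see also \cite{BSV}
for toric manifolds. These vanishing results remove an obstruction but
do not produce an isotopy. Theorem~\ref{thm-torus} produces one for
every torus action, at the price of several circle factors instead of
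one.

\subsection{Hamiltonian actions of compact groups}

Now let $G$ be a compact connected Lie group acting on a monotone $M$,
with equivariant moment map $\Phi:M\to\fg^*$. Fix a maximal torus $T$,
and use an invariant inner product to regard $\ft^*$ as a subspace of
$\fg^*$. Let $\ps$ be the special point of the $T$-action, which is
Weyl invariant, and let $2\rho$ be the sum of the positive roots. Put
$$\cK:={\rm conv}\,\big(G\cdot(\ps+2\kappa\rho)\big),\qquad
S:=\Phi^{-1}(\cK).$$
We call $S$ the {\it special set}. If $G$ is a torus, it is the
special fiber. Thus our main result contains both \cite[Theorem
1.9]{EP} and Theorem~\ref{thm-torus}.

\begin{thm}\label{thm-main}
In this situation the following holds.
\begin{itemize}
\item[(i)] The set $S$ is superheavy with respect to every non-zero
idempotent. Moreover, $c([M],F)\leq\max_SF+n\kappa$ for all $F\in
C^\infty(M)$.
\item[(ii)] Every compact set disjoint from $S$ is $\infty$-stably
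displaceable.
\item[(iii)] A $G$-invariant compact set $X$ is $\infty$-stably
displaceable if and only if $X\cap S$ is.
\end{itemize}
\end{thm}

For spectral estimates in the torus case, see also Ishikawa
\cite[Section 6]{Is}.

\begin{exam}{\rm
No smaller closed convex invariant set can replace $\cK$ in (i) or
(ii). Indeed, take for $M$ the coadjoint orbit of $2\kappa\rho$, a
monotone flag manifold. Then $\ps=0$ and $\cK={\rm conv}\,\Phi(M)$.

For the diagonal action of $SU(2)$ on a product of $k$ unit spheres,
$S=\{|x_1+\ldots+x_k|\leq1\}$. When $k=2$, each level $|x_1+x_2|=r$
with $0<r\leq1$ contains a non-displaceable Lagrangian torus
\cite{FOOO2,OU}. By Theorem~\ref{thm-main}, the levels with $r>1$ are
$\infty$-stably displaceable for every $k$.}
\end{exam}

\subsection{Displacement via closed orbits and Floer planes}

Let $H_t$ be a $1$-periodic Hamiltonian, and let $z$ be a contractible
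$1$-periodic orbit with a spanning disc $u$. Write
$$\cA_H(z,u)=\int_0^1H_t(z(t))\,dt-\int u^*\omega$$
for the action. Write $\hm_H(z,u)$ for the mean index of the
linearized flow, normalized so that a full counterclockwise turn of
$\R^2$ has index $2$. If $M$ is monotone, the {\it augmented action}
(cf. \cite[Section 9]{EP}, \cite{GG})
$$D_H(z):=\cA_H(z,u)+\frac\kappa2\,\hm_H(z,u)$$
does not depend on $u$. Theorem~\ref{thm-main} rests on the following
criterion.

\begin{thm}\label{thm-orbits}
Let $M$ be monotone, and assume that $D_H(z)\leq c$ for all
contractible $1$-periodic orbits $z$ of $H$. Then $c([M],H)\leq
c+n\kappa$, and every compact set on which $H_t>c+n\kappa$ for all $t$
is $\infty$-stably displaceable.
\end{thm}

This gives a version of \cite[Theorem 2.1]{EP} for non-contractible
loops.

\begin{cor}\label{cor-loops}
Let $M$ be monotone. Suppose that $H$ generates a loop, and let
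$I=-D_H$ be its mixed action-Maslov invariant. If $X$ is compact and
$H_t(x)\neq-I$ for all $x\in X$ and all $t$, then $X$ is
$\infty$-stably displaceable.
\end{cor}

The underlying mechanism needs no monotonicity. By {\it Floer data}
for $H$ we mean an $\omega$-compatible almost complex structure $J$
together with a smooth function $F_{s,t}(x)$ on $\R\times\SP^1\times
M$ which vanishes for $s\leq0$ and equals $H_t(x)$ for $s\geq1$. A
{\it Floer plane} is a smooth solution $u:\R\times\SP^1\to M$ of
\begin{equation}\label{eq-floer}
\partial_su+J\big(\partial_tu-X_{F_{s,t}}(u)\big)=0
\end{equation}
with finite energy $\iint|\partial_su|^2$. Its {\it action} is
$$\cA(u):=\iint\big((\partial_sF_{s,t})(u)-|\partial_su|^2\big)\,ds\,dt.$$
The singularity of $u$ at $s=-\infty$ is removable. If $u$ converges
to an orbit $z$ as $s\to+\infty$, then $\cA(u)=\cA_H(z,u)$.

\begin{thm}\label{thm-planes}
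Let $M$ be any closed symplectic manifold. Assume that for some Floer
data for $H$, all Floer planes have action at most $c$. Then every
compact set on which $H_t>c$ for all $t$ is $\infty$-stably
displaceable.
\end{thm}

\subsection{Beyond the monotone case}

Let a torus $T$ act in a Hamiltonian way on an arbitrary closed $M$.
Call $\kappa>0$ {\it admissible} if there are an invariant compatible
$J$ and an invariant closed $2$-form $\sigma$ such that
$$\sigma(v,Jv)\geq0\ \ \forall v\in TM,\qquad
[\omega]=\kappa c_1+[\sigma]\ \text{ on }\pi_2(M).$$
All small $\kappa$ are admissible: subtract from $\omega$ a small
multiple of an invariant form representing $c_1$. The points
\eqref{eq-spec} now depend on $x$, and we put
$$\Delta_\kappa:={\rm conv}\,\{\Phi(x)+\kappa\,w(x)\;:\;x\in M^T\}.$$

\begin{thm}\label{thm-nonmon}
If $\kappa$ is admissible, then every compact set disjoint from
$\Phi^{-1}(\Delta_\kappa)$ is $\infty$-stably displaceable.
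\end{thm}

The case $\sigma=0$ is Theorem~\ref{thm-torus}. For a toric manifold,
$\kappa$ is admissible when $[\omega]-\kappa c_1$ is nef. Then
$\Delta_\kappa$ consists of the points of the moment polytope at
affine distance at least $\kappa$ from every facet. For a small
one-point blow-up of $\C P^2$ and the largest such $\kappa$, one
vertex of $\Delta_\kappa$ carries the non-displaceable fiber near the
exceptional divisor \cite{FOOO1}.

\subsection{Discussion and open questions}

Here is the idea behind Theorem~\ref{thm-planes}. The absence of Floer
planes of large action yields a Lyapunov-type function for
\eqref{eq-floer} which depends on finitely many Fourier coefficients
of a loop. This is in the spirit of Sullivan's duality \cite{Su} and
of the subsolutions of weak KAM theory \cite{CIPP}. Adding this
function to the action functional gives a Hamiltonian delay equation,
in the sense of Albers, Frauenfelder and Schlenk \cite{AFS1}, of the
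type considered in \cite{Fr}. We turn the delay equation into an
ordinary Hamiltonian flow by storing each coefficient in its own
factor $T^*\SP^1$.

The number of factors therefore depends on the set being displaced,
and we have no bound for it. In particular, we do not settle the
question of \cite[Remark 1.11]{EP} in its original form:

\medskip\noindent{\bf Question.} Is every non-special fiber in
Theorem~\ref{thm-torus} already $1$-stably displaceable?

\medskip\noindent Our result shows that a negative answer would need
an obstruction which is destroyed by further circle factors.

\medskip\noindent{\sc Organization of the paper:}
Section~\ref{sec-delay} derives displaceability from families of delay
Hamiltonians. Section~\ref{sec-planes} constructs such families and
proves Theorem~\ref{thm-planes}. Section~\ref{sec-index} proves
Theorem~\ref{thm-orbits} and parts (i), (ii) of
Theorem~\ref{thm-main}, hence Theorem~\ref{thm-torus}.
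Section~\ref{sec-unions} contains a gluing result, which gives part
(iii) and Corollary~\ref{cor-loops}. Theorem~\ref{thm-nonmon} is
proved in Section~\ref{sec-nonmon}.

\section{Detecting displaceability by delay Hamiltonians}
\label{sec-delay}

\subsection{Delay Hamiltonians}

Fix a time interval $[t_0,t_1]$ and maps $\bh_t:M\to\R^N$. A {\it
delay Hamiltonian} is a pair consisting of a Hamiltonian $F_t$ and a
smooth function $U:\R^N\to\R$. We allow $\bh_t$ and $F_t$ to be
piecewise smooth in $t$. We denote the pair by the functional which it
defines on paths $x:[t_0,t_1]\to M$:
$$f(x)=\int F_t(x(t))\,dt+U(y(x)),\qquad
y(x):=\int\bh_t(x(t))\,dt.$$
A {\it trajectory} of $f$ is a path satisfying
$$\dot x=X_{F_t+\eta\cdot\bh_t}(x),\qquad\text{where }\ \eta=dU(y(x)).$$
In a smooth {\it family} $f_s$, both $F$ and $U$ depend on $s$, while
$\bh$ does not. The {\it rate} of a trajectory $x$ of $f_s$ is
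$(\partial_sf_s)(x)$.

\begin{prop}\label{prop-realize}
Let $X\subset M$ be compact and let $f_s$, $s\in\SP^1$, be a family of
delay Hamiltonians. Suppose there is a continuous function $a$ with
$\int_{\SP^1}a<0$ such that every trajectory of $f_s$ with $x(t_1)\in
X$ has rate at most $a(s)$. Then $X$ is $(N+1)$-stably displaceable.
\end{prop}

\begin{proof}
Adding a function of $s$ to $U$ does not change the trajectories. So
we may assume that all the rates in question are negative. Rescale
$\bh$, and $U$ accordingly, so that $y(x)\in(-\frac18,\frac18)^N$ for
all paths $x$. Only the values of $U$ on this cube matter. Hence we
may assume that $U(s,\cdot)$ is $\frac12\Z^N$-periodic, and view it as
a function on $\T^N=\R^N/\Z^N$. Let $R$ bound all $|\partial_{y_i}U|$.

We work on $M\times T^*\T^N\times T^*\SP^1$ with coordinates
$(x;p,q;r,s)$ and the form $\omega+dp\wedge dq+dr\wedge ds$. Choose a
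curve $C\subset T^*\SP^1$, Hamiltonian isotopic to the zero section,
which meets the band $\{|p|\leq R\}$ exactly in the two vertical
segments over $q=0$ and $q=\frac12$. Let $\Psi$ be the composition of
the following three maps, applied in this order:
\begin{itemize}
\item a Hamiltonian diffeomorphism of $T^*\T^N$ taking $\T^N$ to
$C^N$;
\item the flow of $F_{s,t}(x)+p\cdot\bh_t(x)$ over $t\in[t_0,t_1]$;
\item the time-one flow of $U(s,q)$.
\end{itemize}
All these flows are complete. Consider a point of $M\times\T^{N+1}$.
After the first step it has the form $(x_0;p,q;0,s)$ with $(p,q)\in
C^N$. During the second step $p$ and $s$ are constant, and the
$M$-component follows a flow line $x(t)$ of $F_{s,t}+p\cdot\bh_t$. Put
$q'=q+y(x)$. The final point is
$$\Big(x(t_1);\ p-\partial_yU(s,q'),\ q';\
-\int\partial_sF_{s,t}(x(t))\,dt-\partial_sU(s,q'),\ s\Big).$$
Suppose that it lies in $X\times\T^{N+1}$. Then
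$p=\partial_yU(s,q')$, so $|p_i|\leq R$, and therefore every $q_i$ is
$0$ or $\frac12$. By periodicity we may replace $q'$ by $y(x)$. Thus
$x$ is a trajectory of $f_s$ which ends in $X$ and has rate zero, a
contradiction.

So $\Psi^{-1}$ moves $X\times\T^{N+1}$ off $M\times\T^{N+1}$. It
remains to cut off the isotopy away from the trace of this compact
set.
\end{proof}

\subsection{Reduction to closed trajectories}

Floer theory controls only closed trajectories. The next result shows
that this suffices. Its proof pairs the two ends of a path, as in the
graph construction of \cite{AFS2}.

\begin{prop}\label{prop-closed}
Let $f_s$, $s\in[0,1]$, be a family on the time interval $[0,1]$ which
goes from $(F,U)=(0,0)$ to $(F,U)=(H,-c)$. Suppose that all
trajectories with $x(0)=x(1)$ have rate at most $\epsilon$, where
$\epsilon>0$. Then every compact set $X$ on which $H_t>c+3\epsilon$
for all $t$ is $\infty$-stably displaceable.
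\end{prop}

\begin{proof}
Embed $M$ into $\R^d$, with coordinate functions
$\iota_1,\ldots,\iota_d$, and read their indices modulo $d$. On
$M\times M$ put
$$\delta_i(a,b)=\iota_i(b)-\iota_i(a),\qquad
\ell=\tfrac12\sum_{i=1}^d\delta_i^2.$$
The vectors $\eta$ of all trajectories are uniformly bounded. Hence
the set of pairs $(s,x)$, where $x$ is a trajectory of $f_s$, is
compact. So there is $\Lambda>0$ such that on this set
\begin{equation}\label{eq-penalty}
(\partial_sf_s)(x)\leq2\epsilon+\Lambda\,\ell(x(0),x(1)).
\end{equation}

\medskip\noindent{\sc A functional which measures $\ell$:}
Let $j$ be a large integer. Enlarge the time interval to $[-jd,1+jd]$,
extending $F$ and $\bh$ by zero. For $l=1,\ldots,jd$ add to $y(x)$ the
new component
$$v_l(x)=\int_l^{l+1}\iota_l(x(t))\,dt-\int_{-l}^{1-l}\iota_l(x(t))\,dt,$$
and put $P=\frac1{2j}\sum_lv_l^2$.

Let $x$ be a trajectory of $f_s+\lambda P$ with
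$0\leq\lambda\leq\Lambda$. Its restriction to $[0,1]$ is a trajectory
of $f_s$. On $[l,l+1]$ it follows the field $(\lambda
v_l/j)X_{\iota_l}$, and on $[-l,1-l]$ it follows the opposite field.
In particular, $\iota_l(x(t))$ is constant on each of these two
intervals. Set $e_l=(x(-l),x(1+l))\in M\times M$. Then
$v_l=\delta_l(e_{l-1})$, and $e_l$ is the image of $e_{l-1}$ under the
time-$\lambda/j$ flow of
$$Z_l(a,b)=\delta_l(a,b)\,\big(X_{\iota_l}(a),X_{\iota_l}(b)\big).$$
If $x(0)=x(1)$, it follows that $P(x)=0$.

In general, since $d\iota_k(X_{\iota_i})$ is antisymmetric in $i$ and
$k$, we have
$$d\ell(Z_1+\ldots+Z_d)=\sum_{i,k}\delta_i\delta_k
\big(d\iota_k(X_{\iota_i})(b)-d\iota_k(X_{\iota_i})(a)\big)=0.$$
So each of the $j$ successive blocks of $d$ steps changes $\ell$ by
$O(j^{-2})$, while it moves the point by $O(j^{-1})$. Thus the sum of
$v_l^2$ over each block equals $2\ell(e_0)+O(j^{-1})$, and
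\begin{equation}\label{eq-P}
P(x)=\ell(x(0),x(1))+O(j^{-1}).
\end{equation}
The constants depend only on $\Lambda$ and on the embedded manifold
$M$. Fix $j$ so that the error in \eqref{eq-P} is at most
$\epsilon/\Lambda$.

\medskip\noindent{\sc A loop of delay Hamiltonians:}
Concatenate the following three families, each parametrized by
$[0,1]$.

The first is $s\Lambda P$. Its trajectories are constant on $[0,1]$,
so their rate is zero.

The second is $f_s+(1-s)\Lambda P$. By \eqref{eq-penalty} and
\eqref{eq-P}, its rates are at most $3\epsilon$.

The third is $\int_0^1\tau H_{\tau t}(x(t))\,dt-\tau c$, where
$\tau=1-s$. Its trajectories are constant for $t\geq1$. Along a
trajectory,
$$\big(\partial_\tau(\tau H_{\tau t})\big)(x(t))
=\frac{d}{dt}\big(tH_{\tau t}(x(t))\big),\qquad0\leq t\leq1.$$
Hence the rate equals $c-H_\tau(x(1))$. For trajectories ending in $X$
it is bounded above by a constant smaller than $-3\epsilon$.

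Reparametrize the three families to be stationary near their ends. We
get a smooth loop to which Proposition~\ref{prop-realize} applies.
\end{proof}

\section{Floer planes and delay Hamiltonians}\label{sec-planes}

In this section we prove Theorem~\ref{thm-planes}. Fix Floer data
$(F,J)$ as in the theorem, and fix $\epsilon>0$. Embed $M$, with the
metric $\omega(\cdot,J\cdot)$, isometrically into $\R^d$. Write
$\|\cdot\|$ for the norm of $L^2(\SP^1;\R^d)$. Let $\cB$ be the
Sobolev space $H^{-1}(\SP^1;\R^d)$, with the norm
$\|v\|_{-1}^2=\sum_k(1+k^2)^{-1}|\hat v_k|^2$. For a $C^1$ loop $x$ in
$M$ put
$$Y_s(x)=-J\big(\dot x-X_{F_{s,t}}(x)\big)\in L^2,\qquad
b_s(x)=\int_0^1(\partial_sF_{s,t})(x(t))\,dt.$$
Then \eqref{eq-floer} reads $\partial_su=Y_s(u)$. The function $b_s$
is uniformly bounded and vanishes for $s\notin[0,1]$.

\subsection{Approximate solutions}

We shall use the following known regularity statement.

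\begin{lemma}\label{lem-reg}
Let $u\in W^{1,2}_{loc}(\R\times\SP^1;\R^d)$ take values in $M$ and
satisfy \eqref{eq-floer} almost everywhere. Then $u$ is smooth.
\end{lemma}

\begin{proof}
View $J$ as a smooth matrix function on $M$, and put $Z=JX_F$. Then
$\partial_su=-J\partial_tu+Z$ and $\partial_tu=J\partial_su-JZ$.
Therefore
$$(\partial_s^2+\partial_t^2)u
=\partial_t(J(u))\,\partial_su-\partial_s(J(u))\,\partial_tu+g,
\qquad g\in L^2_{loc}.$$
The first two terms form a sum of Jacobians of $W^{1,2}$ functions. By
Wente's lemma \cite[Section 3.1]{He}, a function of two variables
whose Laplacian is such a Jacobian is continuous. So $u$ is
continuous. In a small chart, $J(u)$ is then uniformly close to a
constant matrix. The Calder\'on--Zygmund inequality gives $u\in
W^{1,4}_{loc}$, and elliptic bootstrapping \cite[Appendix B]{MS}
finishes the proof.
\end{proof}

For an integer $j\geq2$ define a Lagrangian on
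$\R\times\cB\times\cB$ by
$$L_j(s,y,v)=\inf_x\Big\{\big(1-\tfrac1j\big)\|Y_s(x)\|^2-b_s(x)
+j\|y-x\|_{-1}+j\|v-Y_s(x)\|_{-1}\Big\},$$
where $x$ runs over all $C^1$ loops in $M$. This function is upper
semicontinuous and bounded below. It is bounded on bounded sets, and
it is non-negative for $s\notin[0,1]$.

\begin{lemma}\label{lem-gap}
There exists $j$ such that every piecewise linear path
$y:[-j,j]\to\cB$ satisfies
$$\int_{-j}^jL_j(s,y(s),y'(s))\,ds\geq-c-\epsilon.$$
\end{lemma}

\begin{proof}
Suppose that for each $j$ some path $y_j$ violates the inequality. The
infimum defining $L_j$ can be taken over a countable dense set of
loops. So we can choose loops $x_j(s)$, measurably in $s$, such that,
with $Y_j=Y_s(x_j(s))$,
\begin{equation}\label{eq-approx}
\int_{-j}^j\Big\{\big(1-\tfrac1j\big)\|Y_j\|^2-b_s(x_j)
+j\|y_j-x_j\|_{-1}+j\|y_j'-Y_j\|_{-1}\Big\}\,ds<-c-\epsilon.
\end{equation}
It follows that $\int\|Y_j\|^2ds$ is bounded, and that $y_j-x_j$ and
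$y_j'-Y_j$ tend to zero in $L^1(I;\cB)$ for every compact interval
$I$. In particular, $\partial_tx_j$ is bounded in $L^2(I\times\SP^1)$.

Each Fourier coefficient of $y_j$ is bounded in $W^{1,1}(I)$. After
passing to a diagonal subsequence, each of them converges in
$L^1_{loc}(\R)$. The Fourier coefficients of $x_j$ have the same
limits. They are uniformly bounded, so they converge in
$L^2_{loc}(\R)$. The bound on $\partial_tx_j$ makes the tails of the
Fourier series uniformly small. Hence $x_j$ converges in
$L^2_{loc}(\R\times\SP^1)$ to a map $u$. Passing to a further
subsequence, we have convergence almost everywhere, so $u$ takes
values in $M$. Moreover, $\partial_tx_j\to\partial_tu$ weakly in
$L^2_{loc}$.

The matrices $J(x_j)$ converge boundedly almost everywhere to $J(u)$,
and likewise $X_F(x_j)\to X_F(u)$. Thus $Y_j\to Y_s(u)$ weakly in
$L^2_{loc}$. Since $y_j\to u$ and $y_j'-Y_j\to0$ in
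$L^1_{loc}(\R;\cB)$, we get $\partial_su=Y_s(u)$ in the sense of
distributions. So $u\in W^{1,2}_{loc}$, and $u$ is smooth by
Lemma~\ref{lem-reg}.

Finally, \eqref{eq-approx} and the weak lower semicontinuity of the
norm give
$$\int_\R\big(\|\partial_su\|^2-b_s(u)\big)\,ds\leq-c-\epsilon.$$
Thus $u$ is a Floer plane with $\cA(u)\geq c+\epsilon$, contrary to
our assumption.
\end{proof}

\subsection{A subsolution}

Fix $j$ as in Lemma~\ref{lem-gap}. Let $E_k\subset L^2$ be the space
of trigonometric polynomials of degree at most $k$, and let $\Pi$ be
the orthogonal projection onto it.

\begin{lemma}\label{lem-sub}
For some $k$ there is a smooth function $U:\R\times E_k\to\R$ which
vanishes for $s\leq-j-1$, equals $-c-\epsilon$ for $s\geq j+1$, and
satisfies
\begin{equation}\label{eq-sub}
\partial_sU(s,\Pi x)+d_yU(s,\Pi x)\cdot\Pi Y_s(x)
\leq\|Y_s(x)\|^2-b_s(x)+\frac{\epsilon}{2j+2}
\end{equation}
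for all $s$ and all $C^1$ loops $x$.
\end{lemma}

\begin{proof}
Define $V$ on $\R\times\cB$ as follows. Put $V=0$ for $s\leq-j$ and
$V=-c-\epsilon$ for $s\geq j$. For $-j<s<j$, let $V(s,y)$ be the
infimum of $\int_{-j}^sL_j$ over all piecewise linear paths
$[-j,s]\to\cB$ ending at $y$. The function $V$ is locally bounded. It
is continuous on $(-j,j)\times\cB$ from above, because $L_j$ is
Lipschitz in $y$ and paths can be translated, truncated and extended.
In particular it is Borel. For all $s,y,v$ and all $\tau>0$,
\begin{equation}\label{eq-dp}
V(s+\tau,y+\tau v)-V(s,y)\leq\int_0^\tau
L_j(s+\theta,y+\theta v,v)\,d\theta.
\end{equation}
Within $(-j,j)$ this follows by concatenating paths. Across $s=-j$ we
use that the starting point of a path is free, and across $s=j$ we use
Lemma~\ref{lem-gap}. In both cases we also use that $L_j\geq0$ for
$|s|\geq j$.

Let $0<\delta<1$. Restrict $V$ to $\R\times E_k$, and let $U$ be its
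convolution with a smooth probability density supported in
$\{|s|\leq\delta/2,\ \|y\|_{-1}\leq\delta/2\}$. Then $U$ has the
required values for $|s|\geq j+1$. Convolve \eqref{eq-dp}, divide by
$\tau$ and let $\tau\to0$. This bounds the left-hand side of
\eqref{eq-sub} by
$$\sup\big\{L_j(s',y',\Pi Y_s(x))\;:\;|s'-s|\leq\delta,\
\|y'-\Pi x\|_{-1}\leq\delta\big\}.$$
To estimate this, use the loop $x$ itself in the definition of $L_j$.
With a constant $C$ independent of $x,s,k,\delta$ we have
$$\|Y_{s'}(x)-Y_s(x)\|+|b_{s'}(x)-b_s(x)|\leq C\delta,\qquad\|x\|\leq C.$$
Also $\|v-\Pi v\|_{-1}\leq\|v\|/k$ for every $v\in L^2$. Hence the
supremum is at most
$$\big(1-\tfrac1j\big)\|Y_s(x)\|^2-b_s(x)
+C_j\big(\delta+\tfrac1k\big)\big(1+\|Y_s(x)\|^2\big),$$
where $C_j$ is independent of $x,s,k,\delta$. Choose $\delta$ and $k$
so that $C_j(\delta+1/k)$ is smaller than both $1/j$ and
$\epsilon/(2j+2)$.
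\end{proof}

\medskip\noindent{\bf Proof of Theorem~\ref{thm-planes}:}
Let $X$ be compact with $H_t>c$ on $X$ for all $t$. Choose $\epsilon$
so that $H_t>c+4\epsilon$ on $X$, and take $U$ from
Lemma~\ref{lem-sub}. Identify $E_k$ with $\R^N$ by an
$L^2$-orthonormal basis $e_1,\ldots,e_N$, and put
$\bh_t(x)=(e_i(t)\cdot x)_{i=1}^N$ for $x\in M\subset\R^d$. Then
$y(x)=\Pi x$. Consider the family of delay Hamiltonians
$$f_s(x)=\int_0^1F_{s,t}(x(t))\,dt+U(s,\Pi x),\qquad|s|\leq j+1.$$

A closed trajectory $x$ of $f_s$ is a smooth loop. With
$\eta=d_yU(s,\Pi x)$ it satisfies
$$Y_s(x)=-JX_{\eta\cdot\bh_t}(x)=\nabla(\eta\cdot\bh_t)(x).$$
Therefore
$$d_yU(s,\Pi x)\cdot\Pi Y_s(x)
=\int_0^1d(\eta\cdot\bh_t)\big(Y_s(x)\big)\,dt=\|Y_s(x)\|^2.$$
So the quadratic terms in \eqref{eq-sub} cancel, and the rate
$b_s(x)+\partial_sU(s,\Pi x)$ is at most $\epsilon/(2j+2)$. Rescale
the parameter interval to $[0,1]$ and apply
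Proposition~\ref{prop-closed}, with $c+\epsilon$ in place of $c$. \qed

\section{Index estimates and the special set}\label{sec-index}

In this section $M$ is monotone. We denote by $CZ$ the Conley--Zehnder
index called $CZ_{matr}$ in \cite{EP}. It equals $n$ at a
non-degenerate minimum of a small Hamiltonian. The mean index $\hm$ is
its homogenization, and has the following properties \cite{SZ,BG}.
\begin{itemize}
\item It is a continuous homogeneous quasi-morphism on the universal
cover of $Sp(2n)$. In particular, it is additive on commuting
elements.
\item It is additive under direct sums and vanishes on paths of
unipotent matrices.
\item For a path with unitary endpoint $A$, it equals
$\frac1\pi\arg\det_\C A$ modulo $2$.
\item For a non-degenerate path, $|CZ-\hm|\leq n$.
\end{itemize}

\subsection{Proof of Theorem~\ref{thm-orbits}}

Fix $\epsilon>0$, and let $H'$ be a non-degenerate Hamiltonian which
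is $C^\infty$-close to $H$. Every contractible $1$-periodic orbit of
$H'$ is close to one of $H$. By continuity we may assume that
$D_{H'}\leq c+\epsilon$. Then for capped orbits of $H'$,
\begin{equation}\label{eq-index}
CZ(z,u)\geq-n\ \ \Longrightarrow\ \ \hm_{H'}(z,u)\geq-2n\ \
\Longrightarrow\ \ \cA_{H'}(z,u)\leq c+\epsilon+n\kappa.
\end{equation}
The number $c([M],H')$ is the action of a capped orbit with $CZ=-n$;
see \cite[Section 9]{EP} or \cite[Section 2]{Is}. Letting $H'\to H$
and $\epsilon\to0$, we get the first claim.

Now choose Floer data for $H'$. Every Floer plane $u$ converges to an
orbit $z$, and the linearization of \eqref{eq-floer} at $u$ is a
Fredholm operator of index $n+CZ(z,u)$; see \cite{PSS} and
\cite[Chapter 12]{MS}. After a generic small perturbation of $F$
supported in $\{0<s<1\}$, all these operators are surjective. Indeed,
a variation $R$ of $F$ contributes the term $\nabla R_{s,t}(u)$. An
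element of the cokernel which annihilates all such terms vanishes for
$0<s<1$, hence everywhere by unique continuation. So the Sard--Smale
theorem applies.

Thus every Floer plane has $CZ(z,u)\geq-n$. By \eqref{eq-index} its
action is at most $c+\epsilon+n\kappa$. If $X$ is compact and
$H_t>c+n\kappa$ on $X$, then $H'_t>c+\epsilon+n\kappa$ on $X$ for
small $\epsilon$ and $H'$ close to $H$. Theorem~\ref{thm-planes}
finishes the proof. \qed

\subsection{Closed orbits of collective Hamiltonians}

We return to the action of $G$, and write
$\Phi_\xi=\langle\Phi,\xi\rangle$. The passage to a fixed point in the
next lemma is also used in \cite[Section 6]{Is}.

\begin{lemma}\label{lem-linear}
If $\xi\in\ft$ and $z$ is a $1$-periodic orbit of $\Phi_\xi$, then
$D_{\Phi_\xi}(z)=\langle\ps,\xi\rangle$.
\end{lemma}

\begin{proof}
Let $Z$ be the component of the fixed set of $\exp\xi$ which contains
$z(0)$. It is a closed $T$-invariant symplectic submanifold, so it
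contains a $T$-fixed point $x$. The orbits starting on $Z$ form a
connected family. Cap them continuously along a path in $Z$ from $x$
to $z(0)$. The action is constant along this path. The maps
$d(\exp\xi)$ at points of $Z$ are unitary for an invariant $J$, and
their eigenvalues are constant. So the mean index is constant modulo
$2$ and, being continuous, is constant. At $x$, with the constant
disc, the action is $\langle\Phi(x),\xi\rangle$ and the mean index is
$2\langle w(x),\xi\rangle$. Now use \eqref{eq-spec}.
\end{proof}

For integral $\xi$ we have $Z=M$, so this argument also shows that
\eqref{eq-spec} is independent of $x$.

\begin{prop}\label{prop-convex}
Let $h:\fg^*\to\R$ be smooth, convex and $G$-invariant, and put
$H=h\circ\Phi$. Then $D_H(z)\leq h(\ps+2\kappa\rho)$ for all
contractible $1$-periodic orbits $z$.
\end{prop}

\begin{proof}
The flow of $H$ is
$\phi_t(x)=\exp\big(t\,dh(\Phi(x))\big)\cdot x$. Put $x=z(0)$. By
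invariance we may assume that $\lambda=\Phi(x)$ lies in the closed
positive Weyl chamber. The vector $\xi=dh(\lambda)$ is fixed by the
stabilizer $G_\lambda$. Hence $\xi\in\ft$, and
$\langle\alpha,\xi\rangle=0$ for every root $\alpha$ orthogonal to
$\lambda$. The loop $z$ is also an orbit of $\Phi_\xi$.

The flows $\phi_t$ and $\exp(t\xi)$ commute. Thus
$\psi_t=\exp(-t\xi)\phi_t$ is the flow of $H-\Phi_\xi$, a function
which has a critical point at $x$. Write $d_x\psi_t=e^{tB}$. Then
\begin{equation}\label{eq-B}
Bv=\big(d^2h(\lambda)\,d\Phi(v)\big)\cdot x,
\end{equation}
where the dot denotes the infinitesimal action of $\fg$. All the maps
$e^{tB}$ commute with $d_x(\exp\xi)$. So the two factors of the path
$d_x\phi_t=d_x(\exp t\xi)\,e^{tB}$, written in a trivialization over a
spanning disc $u$, define commuting elements of the universal cover of
$Sp(2n)$. Therefore
\begin{equation}\label{eq-sum}
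\hm_H(z,u)=\hm_{\Phi_\xi}(z,u)+\hm(\{e^{tB}\}).
\end{equation}

Let $\fm=\fg_\lambda^\perp$. It is the sum of the root planes
$\fm_\alpha$ over the positive roots with $(\lambda,\alpha)>0$. The
subspace $V=\fm\cdot x\subset T_xM$ is symplectic, since $d\Phi$ maps
it isomorphically onto the tangent space of the coadjoint orbit at
$\lambda$. It is the $\omega$-orthogonal sum of the planes
$\fm_\alpha\cdot x$. For $g\in G$ we have
$\psi_t(gx)=\exp(-t\xi)\,g\exp(t\xi)\,x$. So $e^{tB}$ preserves each
plane $\fm_\alpha\cdot x$ and rotates it through the angle $\pm2\pi
t\langle\alpha,\xi\rangle$.

The direction of rotation is given by the sign of the Hessian of
$H-\Phi_\xi$ on this plane. On the orbit $G\cdot x$ this function is
$h(\lambda)-\langle g\lambda,\xi\rangle$. Its Hessian on $\fm_\alpha$
is a positive multiple of
$(\lambda,\alpha)\langle\alpha,\xi\rangle\,|\cdot|^2$. Hence the plane
$\fm_\alpha\cdot x$ contributes $2\langle\alpha,\xi\rangle$ to the
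mean index.

Next consider the $\omega$-orthogonal complement of $V$. It is
$B$-invariant, and consists of the vectors $v$ such that $d\Phi(v)$
annihilates $\fm$. For such $v$, the covector $d\Phi(Bv)$ annihilates
$\fm$. It also annihilates $\fg_\lambda$, because $Bv$ is tangent to
$G\cdot x$ by \eqref{eq-B}. Thus $d\Phi(Bv)=0$, and \eqref{eq-B} gives
$B^2v=0$. So the complement contributes nothing.

The remaining positive roots vanish on $\xi$, and we conclude that
$\hm(\{e^{tB}\})=2\langle2\rho,\xi\rangle$. The actions of $(z,u)$
with respect to $H$ and $\Phi_\xi$ differ by
$h(\lambda)-\langle\lambda,\xi\rangle$. By \eqref{eq-sum} and
Lemma~\ref{lem-linear},
$$D_H(z)=h(\lambda)+\langle\ps+2\kappa\rho-\lambda,\,dh(\lambda)\rangle.$$
By convexity this is at most $h(\ps+2\kappa\rho)$.
\end{proof}

\medskip\noindent{\bf Proof of Theorem~\ref{thm-main} (i) and (ii):}
Given $m,\epsilon>0$, mollify $m\cdot\dist(\cdot,\cK)$ with a radial
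kernel. We get a smooth convex invariant function $h$ with
$$m\cdot\dist(\cdot,\cK)\leq h\leq m\cdot\dist(\cdot,\cK)+\epsilon.$$
By Proposition~\ref{prop-convex}, the Hamiltonian $H=h\circ\Phi$ has
$D_H\leq\epsilon$.

If a compact set $X$ misses $S$, then $H>\epsilon+n\kappa$ on $X$ for
large $m$. So (ii) follows from Theorem~\ref{thm-orbits}.

The same theorem gives $c([M],H)\leq\epsilon+n\kappa$ for all $m$.
Since $c([M],H)\geq\min H$, the set $S$ is non-empty. Given $F$, for
large $m$ we have $F\leq\max_SF+\epsilon+H$. Thus
$c([M],F)\leq\max_SF+n\kappa+2\epsilon$, and $\epsilon$ is arbitrary.
Applying this to $lF$ and letting $l\to\infty$ shows that $S$ is
superheavy with respect to $[M]$. By \cite[Theorem 1.3(i)]{EP} it is
then superheavy with respect to every non-zero idempotent. \qed

\section{Unions of commuting sets}\label{sec-unions}

The following is a geometric counterpart of the result of Mak, Sun and
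Varolgunes \cite{MSV} that a Poisson-commuting union of non-heavy sets
is not heavy. Here $M$ need not be monotone.

\begin{prop}\label{prop-glue}
Let $\Theta:M\to\R^k$ be a smooth map with Poisson-commuting
components, and let $Y\subset\R^k$ be compact. If $\Theta^{-1}(y)$ is
$\infty$-stably displaceable for each $y\in Y$, then so is
$\Theta^{-1}(Y)$.
\end{prop}

We combine the commutator estimate of Hofer geometry with the
construction of \cite[Theorem 2.1]{EP}.

\begin{lemma}\label{lem-comm}
Let $W=M\times T^*\T^N$ with $N\geq1$, and let $Z\subset W$ be
compact. Let $G_1,\ldots,G_l$ be compactly supported Poisson-commuting
functions on $W$ with $\sum G_i\geq1$ on $Z$. If the support of each
$G_i$ can be displaced from $Z$, then $Z\times\SP^1$ can be displaced
from $W\times\SP^1$ in $W\times T^*\SP^1$.
\end{lemma}

\begin{proof}
We work in the universal cover of the compactly supported Hamiltonian
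group of $W$, with the bi-invariant pseudo-norm
$\|g\|=\inf\int\max|H_t|\,dt$. Let $\varphi_i$ displace the support of
$G_i$ from $Z$. Let $g_i$ be the time-$m$ flow of $G_i$, and put
$g_i'=\varphi_ig_i\varphi_i^{-1}$. By bi-invariance, the distance
between $g_1\cdots g_l$ and $g_1'\cdots g_l'$ is at most
$C=2\sum\|\varphi_i\|$, independently of $m$.

Form a contractible loop as follows. First follow the flow of $m\sum
G_i$ for time one, arriving at $g_1\cdots g_l$. Then go to $g_1'\cdots
g_l'$ along a path of length at most $C+1$. Finally undo
$g_1',\ldots,g_l'$ in turn, using the Hamiltonians
$-mG_i\circ\varphi_i^{-1}$, which vanish on $Z$. After a smooth
reparametrization we obtain a loop $\gamma_s$, $s\in\SP^1$. For
$m>C+1$ its Hamiltonian satisfies $H_s\geq a(s)$ on $Z$, where $a$ is
a smooth function with $\bar a:=\int a>0$.

As in the proof of \cite[Theorem 2.1]{EP}, a contraction of the loop
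gives a Hamiltonian isotopy from the identity to
$$(x,r,s)\mapsto(\gamma_sx,\ r-H_s(\gamma_sx),\ s).$$
Compose this map with the Hamiltonian shift $r\mapsto r+a(s)-\bar a$.
Every point in the image of $W\times\SP^1$ which lies over $Z$ now has
$r\leq-\bar a<0$. So the inverse map, suitably cut off, displaces
$Z\times\SP^1$ from $W\times\SP^1$.
\end{proof}

\medskip\noindent{\bf Proof of Proposition~\ref{prop-glue}:}
Let $y\in Y$. Apply Lemma~\ref{lem-comm} with $l=1$ to a bump function
with displaceable support. We find that for some $N$ the set
$\Theta^{-1}(y)\times\T^N$ can be displaced from $M\times\T^N$. This
property persists when $N$ is increased, and when the set is replaced
by a small neighborhood.

By compactness of $Y$, for a single $N$ there are functions
$\chi_1,\ldots,\chi_l\geq0$ on $\R^k$ with $\sum\chi_i\geq1$ on $Y$,
and a bump function $\chi(p)$ with $\chi(0)=1$, such that the support
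of each $G_i=\chi_i(\Theta)\chi(p)$ can be displaced from
$M\times\T^N$. The functions $G_i$ commute. Apply Lemma~\ref{lem-comm}
to $Z=\Theta^{-1}(Y)\times\T^N$. \qed

\medskip\noindent{\bf Proof of Theorem~\ref{thm-main} (iii):}
One direction is trivial. Suppose that $X\cap S$ is $\infty$-stably
displaceable. Choose smooth invariant functions $\Theta_1\geq0$ on $M$
and $h\geq0$ on $\fg^*$ whose zero sets are $X$ and $\cK$
respectively. Then $\Theta_1$ commutes with $\Theta_2=h\circ\Phi$. The
fiber of $\Theta=(\Theta_1,\Theta_2)$ over $(0,0)$ is $X\cap S$. Its
other fibers over $Y=\Theta(X)$ miss $S$, so they are covered by (ii).
Since $X=\Theta^{-1}(Y)$, Proposition~\ref{prop-glue} applies. \qed

\medskip\noindent{\bf Proof of Corollary~\ref{cor-loops}:}
Split $X$ into disjoint compact sets $X_\pm$ according to the sign of
$H_t+I$. The Hamiltonians $mH_{mt}$ and $-mH_{-mt}$ generate iterates
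of the loop and of its reverse. They have $D=-mI$ and $D=mI$
respectively. For large $m$, Theorem~\ref{thm-orbits} applies to the
first one and $X_+$, and to the second one and $X_-$. Now use
Proposition~\ref{prop-glue} with a function $\Theta$ such that
$\Theta^{-1}(\pm1)=X_\pm$. \qed

\section{Torus actions on non-monotone manifolds}\label{sec-nonmon}

In this section we prove Theorem~\ref{thm-nonmon}. Take $J$ and
$\sigma$ from the definition of admissibility. Fix an integral vector
$\xi\in\ft$, and put $H=\langle\Phi,\xi\rangle$ and
$\mu=\max_{\Delta_\kappa}\langle\cdot,\xi\rangle$. We claim that for
suitable Floer data,
\begin{equation}\label{eq-claim}
\cA(u)\leq\mu+n\kappa+1\quad\text{for all Floer planes }u.
\end{equation}

The claim implies the theorem. Indeed, for any $y\notin\Delta_\kappa$
we can choose $\xi$ so that $\langle y,\xi\rangle>\mu+n\kappa+1$. Then
$\Phi^{-1}(y)$ is $\infty$-stably displaceable by
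Theorem~\ref{thm-planes}. Given a compact set $X$ disjoint from
$\Phi^{-1}(\Delta_\kappa)$, apply Proposition~\ref{prop-glue} to
$\Theta=\Phi$ and $Y=\Phi(X)$.

\medskip\noindent{\sc A Hamiltonian for $\sigma$:}
The $1$-form $\sigma(\cdot,X_H)$ is closed, and it vanishes on the
minimum set of $H$. Every loop in $M$ is homotopic to a loop in this
set, because $H$ is Morse--Bott with even indices. Hence
$\sigma(\cdot,X_H)=d\psi$ for some function $\psi$, which is constant
along the orbits of $H$.

For a capped orbit $(z,u)$ of $H$ consider the difference of the two
sides of
\begin{equation}\label{eq-psi}
\cA_H(z,u)+\frac\kappa2\,\hm_H(z,u)=\psi(z)-\int u^*\sigma.
\end{equation}
It is independent of $u$, since $[\omega]=\kappa c_1+[\sigma]$ on
$\pi_2(M)$. It is also locally constant in $z$. So we can normalize
$\psi$ to make \eqref{eq-psi} hold for all $(z,u)$. At a $T$-fixed
point $x$ this gives $\psi(x)=\langle\Phi(x)+\kappa w(x),\xi\rangle$.

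Since $d\psi(\nabla H)=\sigma(X_H,JX_H)\geq0$, the function $\psi$
attains its maximum on the critical set of $H$. It is constant on each
component of that set, and each component contains a $T$-fixed point.
Therefore $\max\psi=\mu$.

\medskip\noindent{\sc Proof of \eqref{eq-claim}:}
Take $F_{s,t}=\beta(s)H+R_{s,t}$, where $\beta$ increases from $0$ to
$1$ on $[0,1]$, and $R$ is $C^1$-small and supported in $\{0<s<1\}$.
Let $u$ be a Floer plane. Since $J$ is invariant, the map
$\exp(-t\xi)\,u(s,t)$ is $J$-holomorphic for $s\geq1$, and so it has a
removable singularity at $+\infty$. Thus $u$ converges to an orbit
$z$, and it defines a holomorphic section of the Hamiltonian fibration
over $\SP^2$ associated with the loop $\exp(t\xi)$. The Fredholm index
of this section is $2n+\hm_H(z,u)$; see \cite{Se} and \cite[Chapter
8]{MS}. As in Section~\ref{sec-index}, for generic $R$ all these
sections are regular. Hence $\hm_H(z,u)\geq-2n$.

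Equation \eqref{eq-floer} says that $J\partial_su=\partial_tu-\beta
X_H-X_R$. So
$$0\leq\sigma(\partial_su,J\partial_su)
=\sigma(\partial_su,\partial_tu)-\beta\,\partial_s(\psi\circ u)
-\sigma(\partial_su,X_R).$$
Integrating by parts, and using $\beta'\geq0$ and $\psi\leq\mu$, we
get
$$\psi(z)-\int u^*\sigma\leq\mu+
\|\sigma\|_{C^0}\|X_R\|_{C^0}\Big(\iint|\partial_su|^2\Big)^{1/2}.$$
Suppose that $u$ violates \eqref{eq-claim}. By the definition of
$\cA(u)$, its energy is then bounded by a constant independent of $u$
and of the small perturbation $R$. For sufficiently small $R$ the last
term above is therefore less than $1$. Now \eqref{eq-psi} and the
index bound give $\cA(u)<\mu+1+n\kappa$, a contradiction. This proves
\eqref{eq-claim} and Theorem~\ref{thm-nonmon}. \qed

\end{document}
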